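\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sw}{\mathsf{w}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Short Sums of Hecke Eigenvalues in the Level Aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Burgess's theorem for holomorphic and Maass newforms of large level and trivial nebentypus. Let $N$ be cube-free, with radical $Q$. The Hecke eigenvalues of \textit{any two} distinct newforms of level dividing $N$ are orthogonal, with a power saving, in sums of length at least $Q^{1+\varepsilon}$. The eigenvalues of a single newform cancel from length $Q^{1/2+\varepsilon}$. When $N$ is a square, these lengths are the square roots of those given by the convexity bound. The results apply to all elliptic curves over $\mathbb{Q}$.
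\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a holomorphic or Maass cuspidal newform for $\Gamma_0(N)$, of bounded weight or Laplace eigenvalue. Normalize its Hecke eigenvalues so that the Ramanujan conjecture reads $|\lambda_f(p)|\leq 2$. A basic problem is to find how large $X$ must be, in terms of the level, before the sums
\begin{equation}\label{sums}
\sum_{n\leq X}\lambda_f(n)\qquad\text{and}\qquad\sum_{n\leq X}\lambda_{f_1}(n)\lambda_{f_2}(n),\quad f_1\neq f_2,
\end{equation}
are $O(X^{1-\delta})$. The convexity bound gives the ranges $X\geq N^{1/2+\varepsilon}$ and $X\geq N^{1+\varepsilon}$ respectively. They correspond to the P\'olya--Vinogradov inequality. For Dirichlet characters of cube-free conductor, Burgess \cite{Bur63} lowered the range from the square root of the conductor to the fourth root.

\medskip

For the sums \eqref{sums}, progress has come through subconvexity (cf.\ \cite{DFI94}, \cite{MV10}, and \cite{Lam17} for the weight aspect). Humphries and Yang \cite{HY26} recently obtained an exponent which corresponds to $X\geq N^{31/32+\varepsilon}$ in the second sum, when $f_2$ is fixed. When $f$ is the twist of a fixed form by a character of prime modulus, Ghosh \cite{Gho21} reached $X\geq N^{1/3+\varepsilon}$ in the first sum. A zero-free half-plane has been announced for Dirichlet $L$-functions \cite{Ope26}, but we know of no counterpart for a general newform.

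\medskip

Two difficulties stand in the way of the fourth root. The first is that a bound $C^{\theta}$ on the critical line, with $C$ the conductor, only gives cancellation beyond $C^{2\theta}$. One would need $\theta=1/8$, which is well past the Weyl exponent $1/6$ (cf.\ \cite{PY20}). The second is that Burgess shifts the variable of summation and uses the periodicity of the character. Hecke eigenvalues are not periodic.

\medskip

We get around both difficulties in three steps.
\begin{itemize}
\item We regard a newform as a bounded function on $\mathrm{SL}_2(\R)$ with values in a representation of a finite group. The second sum in \eqref{sums} becomes a horocycle period, in which the two forms are paired by an operator $U$ that commutes with the Borel subgroup only.
\item A long horocycle passes near a given point many times, and each passage contributes a conjugate of $U$. We bound traces of words in these conjugates by Deligne's theorem. It follows that their average has very few large singular values.
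\item The passages remain close to each other for a long time. Hence a large period would produce many large singular values, which is impossible.
\end{itemize}

\subsection{Orthogonality of Two Newforms}
For $N\geq 1$ put
\begin{equation}\label{Q}
q=\prod_{p^k\| N,\ 1\leq k\leq 2}p,\qquad M=\prod_{p^k\| N,\ k\geq 3}p^k,\qquad Q=Mq.
\end{equation}
Thus $Q$ is the radical of $N$ when $N$ is cube-free.

\begin{thmx}[Orthogonality]\label{A}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $f_1\neq f_2$ be newforms with trivial nebentypus, and let $N$ be the least common multiple of their levels. Then
\[
\sum_{n\leq X}\lambda_{f_1}(n)\lambda_{f_2}(n)\ll X^{1-\delta}\qquad\text{for all }X\geq Q^{1+\varepsilon}.
\]
The implied constant depends only on $\varepsilon$ and on a bound for the weights or Laplace eigenvalues.
\end{thmx}

\begin{cor}\label{dist}
In the setting of Theorem \ref{A}, there is a prime $\ell\nmid N$ with $\ell\ll Q^{1+\varepsilon}$ and $\lambda_{f_1}(\ell)\neq\lambda_{f_2}(\ell)$.
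\end{cor}

For $N=q^2$ this gives $\ell\ll N^{1/2+\varepsilon}$, while Sturm's bound is $N^{1+o(1)}$.

\subsection{Cancellation for a Single Newform}

\begin{thmx}[Burgess Range]\label{B}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $f$ be a newform of level $N$ with trivial nebentypus. Then
\[
\sum_{n\leq X}\lambda_f(n)\ll X^{1-\delta}\qquad\text{for all }X\geq Q^{1/2+\varepsilon},
\]
with the implied constant as in Theorem \ref{A}.
\end{thmx}

\begin{cor}\label{sign}
There is $n\ll Q^{1/2+\varepsilon}$, coprime to $N$, with $\lambda_f(n)<0$.
\end{cor}

For $N=q^2$ the exponent of $N$ is $1/4+\varepsilon$. Matom\"aki's bound \cite{Mat12}, valid for all levels, has exponent $3/8$.

Elliptic curves over $\mathbb{Q}$ are modular, and their conductor exponents are at most $8$ at $2$, at most $5$ at $3$, and at most $2$ elsewhere. So the two theorems contain the following statement.

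\begin{cor}[Elliptic Curves]
Let $E,E'$ be non-isogenous elliptic curves over $\mathbb{Q}$ with good reduction outside a finite set of primes with product $P$. Then
\[
\sum_{n\leq X}\frac{a_E(n)}{\sqrt n}\ll_\varepsilon X^{1-\delta}\ \ (X\geq P^{\frac12+\varepsilon}),\qquad
\sum_{n\leq X}\frac{a_E(n)a_{E'}(n)}{n}\ll_\varepsilon X^{1-\delta}\ \ (X\geq P^{1+\varepsilon}).
\]
\end{cor}

\begin{remark}
\begin{enumerate}
\item[(i).] The proofs give $\delta\gg\varepsilon^2$ in Theorem \ref{A} and $\delta\gg\varepsilon^3$ in Theorem \ref{B}, for $\varepsilon<1$. They give nothing new at the central point.
\item[(ii).] The gain comes from the primes with $p^2\|N$. For squarefree $N$ the theorems only recover the convexity range.
\item[(iii).] Several ideas are borrowed. The count of degenerate tuples follows Burgess \cite{Bur63}. Averaging a period along a unipotent subgroup is due to Venkatesh \cite{Ven10}, and playing a multiplicity against a trace is due to Sarnak and Xue \cite{SX91}. Deducing pointwise bounds for complete sums from their moments is in the spirit of Xu \cite{Xu20}. Related uses of finite linear groups appear in \cite{FKM15} and \cite{Pas25}.
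\end{enumerate}
\end{remark}

\subsection{Structure of This Paper}
The trace estimate over finite fields is proved in \S\ref{local}. The vector-valued forms are constructed in \S\ref{forms}, and their period is bounded in \S\ref{period}. The theorems and corollaries are deduced in \S\ref{appl}.

\subsection{Notation}
Let $G=\mathrm{SL}_2(\R)$, $\Gamma=\mathrm{SL}_2(\Z)$, and
\[
\sn(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad
\sa(y)=\begin{pmatrix}y^{1/2}&\\&y^{-1/2}\end{pmatrix},\qquad
\sw=\begin{pmatrix}&-1\\1&\end{pmatrix}.
\]
Let $\Gamma_\infty=\sn(\Z)$. Let $\Gamma^0(M)\subseteq\Gamma$ consist of the matrices whose upper right entry is divisible by $M$. The top row identifies $\Gamma^0(M)\backslash\Gamma$ with $\PP^1(\Z/M)$. We write $v(g)$ for the bottom row of $g$, and $\omega(d)$ for the number of prime factors of $d$. For an operator $A$ we put $\|A\|_r=(\tr (AA^*)^{r/2})^{1/r}$, and $\|A\|_\infty$ is the operator norm.

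We assume $0<\varepsilon<1$. Implied constants may depend on $\varepsilon$ and on the bound for the archimedean parameters. Note that $N\leq Q^2$. We use the estimates
\begin{equation}\label{hecke}
\lambda_f(n)\ll n^{7/64+o(1)},\qquad \sum_{n\leq X}|\lambda_f(n)|^4\ll X(NX)^{o(1)}.
\end{equation}
The first is from \cite{KS03}. The second follows from \cite[Theorem 2]{Li10} applied to the symmetric square; it is immediate for holomorphic or dihedral forms.

\section{Traces of Words over a Finite Field}\label{local}

\subsection{The Operator $U$}\label{defU}
Fix a prime $p$ and a nontrivial character $\psi$ of $\F_p$. Let $(\rho,V)$ be a generic irreducible unitary representation of $\mathrm{PGL}_2(\F_p)$. We recall some facts from \cite{PS83}. The $\sn(\F_p)$-fixed subspace has dimension at most $2$. Its orthogonal complement has an orthonormal \textit{Kirillov basis} $(e_a)_{a\in\F_p^\times}$, with
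\[
\rho(\sn(x))e_a=\psi(ax)e_a,\qquad \rho(\diag(t,1))e_a=e_{a/t}.
\]
To $V$ are attached an algebra $K\in\{\F_p\times\F_p,\F_{p^2}\}$ and a character $\nu$ of $K^\times/\F_p^\times$, and
\begin{equation}\label{bessel}
\langle\rho(\sw)e_a,e_c\rangle=\pm\frac1p\sum_{t\in K^\times,\ \Nm t=ac}\nu(t)\psi(\Tr t),
\end{equation}
where the sign depends only on $K$. Over $\F_{p^2}$ the algebra splits, and $\nu$ becomes a pair of characters $\{\chi,\chi^{-1}\}$ which determines $V$. Non-isomorphic representations therefore have \textit{disjoint} pairs.

Given two such representations $V_1,V_2$, define $U:V_1\to V_2$ by $Ue_a=e_a$, and $U=0$ on the $\sn(\F_p)$-fixed vectors. This operator commutes with the Borel subgroup. So
\[
U_\gamma:=\rho_2(\gamma)^{-1}U\rho_1(\gamma),\qquad\gamma\in\mathrm{SL}_2(\F_p),
\]
depends only on the line spanned by $v(\gamma)$.

\begin{prop}\label{trace}
Let $V_1\not\simeq V_2$ and let $r\geq4$ be even. Suppose that at least four lines occur exactly once among those spanned by $v(\gamma_1),\dots,v(\gamma_r)$. Then
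\[
\tr\big(U_{\gamma_1}U_{\gamma_2}^*\cdots U_{\gamma_{r-1}}U_{\gamma_r}^*\big)\ll_r1.
\]
\end{prop}

\subsection{Reduction to Hypergeometric Sums}
We may assume $p>r$. After multiplying all $\gamma_i$ on the right by one matrix, we may take $\gamma_i=\sw\sn(x_i)$ with $x_i\in\F_p$. Compress each $U_{\gamma_i}$ to the span of the Kirillov bases. This alters it by an operator of rank at most $4$ and norm at most $2$, so the trace changes by $O_r(1)$. By \eqref{bessel} we have $\langle U_{\sw\sn(x)}e_a,e_b\rangle=\pm W_x(a,b)$, where, with $\F=\F_p$,
\begin{align*}
W_x(a,b)&=|\F|^{-1/2}\,\psi(x(a-b))\,H(a/b),\\
H(s)&=|\F|^{-3/2}\sum_{\Nm t_1=s\Nm t_2}\nu_1(t_1)\overline{\nu_2}(t_2)\,\psi(\Tr t_1-\Tr t_2).
\end{align*}
Transposition only reorders the points. So it suffices to bound
\begin{equation}\label{T}
\mathcal T(x):=\tr\big(W_{x_1}W_{x_2}^*\cdots W_{x_r}^*\big)=|\F|^{-r/2}\sum_{m\in(\F^\times)^r}L(m)\,\psi(\ell_x(m))
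\end{equation}
when four of the $x_i$ occur exactly once. Here indices are read modulo $r$, and
\[
L(m)=\prod_iH_i(m_i/m_{i+1}),\qquad \ell_x(m)=\sum_ix_i(m_i-m_{i+1}).
\]
For odd $i$ we have $H_i=H$. For even $i$ we have $H_i(s)=\overline{H(1/s)}$, which is $H$ with $\nu_1$ and $\nu_2$ exchanged.

These definitions make sense over every finite extension $\F$ of $\F_p$, on composing the characters with the norm and trace. The sum $-H_i$ is then the trace function of a sheaf $\mathcal H_i$ on $\mathbb G_m$, the direct image with compact support along $\Nm t_1/\Nm t_2$ (or its reciprocal). Over $\F_{p^2}$ this is a hypergeometric sheaf of type $(2,2)$ with disjoint characters. By \cite[Theorem 8.4.2]{Kat90}, it is lisse of rank $2$ on $\PP^1-\{0,1,\infty\}$, geometrically irreducible, pure of weight $0$ in our normalization, and tame. Moreover $|H_i|\leq2$ on all of $\F^\times$.

Fix four indices at which $x_i$ occurs once. We let these four coordinates vary and keep the others fixed.

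\subsection{The Mean Square}

\begin{lemma}\label{mean}
The average of $|\mathcal T(x)|^2$ over the four variable coordinates in $\F^4$ is bounded independently of $\F$.
\end{lemma}

\begin{proof}
The matrix $W_x$ is unitarily conjugate to $W_0$, which is diagonalized by the characters $\chi$ of $\F^\times$. The eigenvalues are $|\F|^{-1/2}\sum_sH(s)\chi(s)$. Deligne's theorem \cite{Del80} and the irreducibility of $\mathcal H_1$ give $\|W_x\|_\infty\ll1$.

Put $\mathcal A=|\F|^{-1}\sum_xW_x\otimes\overline{W_x}$. The average in question is the trace of a product in which four factors are $\mathcal A$ or $\mathcal A^*$ and the others have bounded norm. By H\"older's inequality it is $\ll_r\|\mathcal A\|_4^4$. Now take $r=4$ in \eqref{T}, extend $L$ by zero, and write $\mathbf 1=(1,1,1,1)$. Orthogonality of characters gives
\begin{equation}\label{four}
\|\mathcal A\|_4^4=\frac1{|\F|^4}\sum_{x\in\F^4}|\mathcal T(x)|^2=\frac1{|\F|^4}\sum_{m\in\F^4/\F\mathbf 1}\Big|\sum_{t\in\F}L(m+t\mathbf 1)\Big|^2.
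\end{equation}
The $O(|\F|^2)$ classes with two equal coordinates contribute $O(1)$.

Suppose the $m_i$ are distinct. Let $\mathcal G_i$ be the pullback of $\mathcal H_i$ under $t\mapsto(m_i+t)/(m_{i+1}+t)$. It is irreducible, tame, and lisse away from $-m_i,-m_{i+1},\infty$. In the geometric fundamental group of $\mathbb A^1-\{-m_1,\dots,-m_4\}$, let $I_i$ be the closed normal subgroup generated by inertia at $-m_i$. The normal subgroup $[I_1,I_2]\subseteq I_1\cap I_2$ acts trivially on $\mathcal G_2,\mathcal G_3,\mathcal G_4$.

By tameness, the monodromy group of $\mathcal G_1$ is topologically generated by one element of the image of $I_1$ and one of the image of $I_2$. These do not commute, as $\mathcal G_1$ is irreducible of rank $2$. So $[I_1,I_2]$ acts nontrivially on $\mathcal G_1$, and by normality it has no coinvariants there. It follows that $\bigotimes_i\mathcal G_i$ has no coinvariants. By Deligne's theorem the inner sum in \eqref{four} is $O(|\F|^{1/2})$, and \eqref{four} is $O(1)$.
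\end{proof}

\subsection{Proof of Proposition \ref{trace}}
Let $S\subset\mathbb A^4$ be the open set on which the four variable coordinates differ from each other and from the fixed ones.

\begin{lemma}\label{lisse}
Over all finite extensions of $\F_p$, the function $\mathcal T$ on $S$ is a fixed integral combination of trace functions of mixed lisse sheaves.
\end{lemma}

\begin{proof}
The function $L$ is invariant under scaling. Summing over the scalars gives
\begin{equation}\label{proj}
\mathcal T(x)=|\F|^{1-r/2}\sum_{[m],\ \ell_x(m)=0}L(m)-|\F|^{-r/2}\sum_{[m]}L(m),
\end{equation}
where $[m]\in\PP^{r-1}(\F)$ has no zero coordinate. The second term does not depend on $x$.

Consider the hyperplanes $m_i=0$, $m_i=m_{i+1}$ and $\ell_x=0$. An intersection of hyperplanes of the first two kinds is spanned by indicator vectors of disjoint cyclic intervals. On the interval $\{i+1,\dots,j\}$ the form $\ell_x$ takes the value $x_j-x_i$, and on the whole cycle it vanishes. Whether $x_i=x_j$ is independent of $x\in S$. Hence every intersection of our hyperplanes has constant dimension over $S$.

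Split the first sum in \eqref{proj} according to which equalities $m_i=m_{i+1}$ hold. Each stratum is the complement, in a projective bundle over $S$, of hyperplanes with constant intersection pattern. The sheaf $\bigotimes_i\mathcal H_i(m_i/m_{i+1})$ is lisse on it. Blow up the intersections in order of increasing dimension, as in \cite{DP95}. This gives a smooth proper $S$-scheme in which the boundary is a divisor with relative normal crossings. The sheaf is tame along the boundary, since its nonconstant factors are pulled back from tame sheaves on $\PP^1-\{0,1,\infty\}$. In this situation the higher direct images with compact support are lisse on $S$ \cite[4.7.1]{Kat80}. They are mixed by \cite{Del80}.
\end{proof}

After cancellation, $\mathcal T=\sum_jn_jt_j$, where $n_j\neq0$ and the $t_j$ are trace functions of distinct irreducible lisse sheaves $\mathcal F_j$. Each $\mathcal F_j$ is pure. Let $\kappa$ be the largest weight. If $\mathcal F_i$ and $\mathcal F_j$ have weight $\kappa$, then the trace formula and \cite{Del80} give
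\[
p^{-k(4+\kappa)}\sum_{x\in S(\F_{p^k})}t_i(x)\overline{t_j(x)}=\sum_\zeta\zeta^k+o(1),\qquad k\to\infty.
\]
Here $\zeta$ runs over the Frobenius eigenvalues on the geometric coinvariants of $\mathcal F_i\otimes\mathcal F_j^\vee$. They have modulus one, and $\zeta=1$ occurs exactly when $i=j$. So the Ces\`aro limit in $k$ of $p^{-k(4+\kappa)}\sum_x|\mathcal T(x)|^2$ is at least $1$. Lemma \ref{mean} forces $\kappa\leq0$. Therefore, for a given $x\in S(\F_p)$, the value of $\mathcal T(x)$ over $\F_{p^k}$ stays bounded as $k\to\infty$.

Finally, open the sums $H_i$ in \eqref{T}. We obtain a character sum which, over $\overline{\F}_p$, is defined by $O_r(1)$ polynomials of degree $O_r(1)$ in $O_r(1)$ variables. The sum of its Betti numbers is $O_r(1)$, uniformly in $p$ and in the characters \cite[Theorem 12]{Kat01}. So the value of $\mathcal T(x)$ over $\F_{p^k}$ has the form $\sum\pm\alpha^k$, with $O_r(1)$ terms. Since it is bounded in $k$, the $\alpha$ which survive cancellation have $|\alpha|\leq1$. Taking $k=1$ proves the proposition.\qed

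\section{Vector-Valued Automorphic Forms}\label{forms}

Let $q,M,Q$ be as in \eqref{Q}. For $p\mid q$ choose the additive characters so that $\prod_{p\mid q}\psi_p(x)=e(\overline Mx/q)$. Let $(\rho,V)=\bigotimes_{p\mid q}(\rho_p,V_p)$, with each $V_p$ as in \S\ref{defU}. The Kirillov bases give vectors $e_a\in V$, $a\in(\Z/q)^\times$.

A \textit{form of type $V$} is a smooth function $\Psi:G\to V$ such that $\Psi(\gamma g)=\rho(\gamma)\Psi(g)$ for $\gamma\in\Gamma^0(M)$. Its size is defined by
\[
\mathcal S(\Psi)^2=\max_{\mathcal D}\ \sup_{g\in G}\ \frac1M\sum_{\gamma\in\Gamma^0(M)\backslash\Gamma}\|(\mathcal D\Psi)(\gamma g)\|^2,
\]
where $\mathcal D$ runs over monomials of degree at most $4$ in a fixed basis of left-invariant vector fields. For $(n,q)=1$ and $Z>0$, its Fourier coefficients $c(n;Z)$ are defined by
\begin{equation}\label{coef}
\big\langle\Psi(\sn(x)\sa(Q/Z)),e_a\big\rangle=\sum_{n\equiv a\ (q)}c(n;Z)\,e(nx/Q).
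\end{equation}
A \textit{$\Delta$-weight} is a real smooth function supported in a fixed compact subset of $(0,\infty)$, whose $j$-th derivative is $O_j(\Delta^j)$ for all $j\geq0$. Here $\Delta\geq2$.

\subsection{Forms Attached to a Newform}
Let $f$ have trivial nebentypus and level dividing $N$, and let $\pi=\bigotimes\pi_v$ be its automorphic representation. For $p\mid q$ the conductor exponent of $\pi_p$ is at most $2$. So the space of vectors fixed by the principal congruence subgroup of level $p$ is nonzero. As a representation of $\mathrm{PGL}_2(\F_p)$ it is a principal series, a twist of the Steinberg representation, or cuspidal. Let $V_p(f)$ be the dual of its unique generic constituent, and let $V(f)=\bigotimes_{p\mid q}V_p(f)$.

\begin{lemma}\label{newform}
Let $W$ be a $\Delta$-weight. There is a form $\Psi$ of type $V(f)$ with
\[
c(n;Z)=\lambda_f(n)n^{-1/2}W(n/Z),\qquad\mathcal S(\Psi)\ll\Delta^{O(1)}Q^{o(1)},
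\]
where $c(n;Z)=0$ for $n\leq 0$.
\end{lemma}

\begin{proof}
Realize each $\pi_v$ in its Kirillov model, with invariant norm $\int|\cdot|^2d^\times y$ and $\operatorname{vol}(\Z_p^\times)=1$. At infinity take the vector $W$. At $p\nmid Q$ take the new vector $W_p$, with $W_p(1)=1$. At $p^k\|M$ take $y\mapsto W_p(p^ky)$, which is fixed by the matrices in $\mathrm{GL}_2(\Z_p)$ with upper right entry in $p^k\Z_p$. At the primes dividing $q$ take a variable vector $u\in V(f)^\vee$. Let $\varphi_u$ be the resulting cusp form, and let $\Psi(g)$ be the functional $u\mapsto\varphi_u(g)$. Then $\Psi$ is of type $V(f)$.

At $p\mid q$, a vector on which $\sn(\Z_p)$ acts by a nontrivial character is supported on one coset $aQ^{-1}(1+p\Z_p)$, and is constant there. Let $u_a$ be the product of the indicator functions of these cosets. Take the $e_a$ dual to the $u_a$, and scale the norm of $V(f)$ to make them orthonormal. The Whittaker expansion of $\varphi_{u_a}$ gives the stated coefficients.

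The function $h(g)=M^{-1}\sum_\gamma\|\Psi(\gamma g)\|^2$ is $\Gamma$-invariant. It is a finite sum of squared absolute values of cusp forms, whose components $v_j$ in $\bigotimes_{p\mid Q}\pi_p$ have two properties. The tensor $\sum_jv_j\otimes\overline{v_j}$ is invariant under $\prod_{p\mid Q}\mathrm{GL}_2(\Z_p)$, and
\[
\sum_j\|v_j\|^2=\prod_{p\mid q}\frac{\dim V_p(f)}{p-1}\prod_{p\mid M}\Big(1+\frac1p\Big)\|W_p\|^2\ll Q^{o(1)}.
\]
So $m(\xi)=\sum_j|v_j(\xi)|^2$ depends only on the valuations of $\xi$, and vanishes unless $Q\xi$ is integral. Also $\sum_\xi m(\xi)\ll Q^{o(1)}$, where $\xi$ runs over the positive rationals composed of primes dividing $Q$. For $\kappa\in\mathrm{SO}(2)$, Parseval's formula gives
\[
\int_0^1h(\sn(x)\sa(y)\kappa)\,dx=\sum_\xi m(\xi)\sum_{n\neq0,\ (n,Q)=1}\frac{\lambda_f(|n|)^2}{|n|}\,\big|(\pi_\infty(\kappa)W)(\xi ny)\big|^2.
\]
We have $(\pi_\infty(\kappa)W)(y)\ll\Delta^{O(1)}\min(|y|^{1/4},|y|^{-1})$. Indeed such a bound holds with a Sobolev norm of $W$ \cite[Proposition 3.2.3]{MV10}, and the Lie algebra acts on the Kirillov model by differential operators (cf.\ \cite{BH08}). By \eqref{hecke}, the integral is $\ll\Delta^{O(1)}Q^{o(1)}$ for $y\geq\sqrt3/2$.

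The same argument applies to each derivative of $\Psi$. On this region $\partial_x$ is a bounded combination of left-invariant vector fields. So the inequality $\sup_xh\leq\int_0^1(h+|\partial_xh|)\,dx$ and Cauchy--Schwarz give the pointwise bound on a Siegel set, and hence everywhere.
\end{proof}

\subsection{A Theta Series}
Let $w$ be a $\Delta$-weight supported in $[1,2]$, and put
\begin{equation}\label{K}
K(u,v)=w(u)w(v)-w(2u)w(v/2).
\end{equation}
The second term is subtracted to make the following form bounded.

\begin{lemma}\label{theta}
There is a form $\Psi$ of type $\bigotimes_{p\mid q}\mathrm{St}_p$ with $\mathcal S(\Psi)\ll\Delta^{O(1)}Q^{o(1)}$ and
\[
c(n;Z)=Z^{-1/2}\sum_{ab=n}K\big(a/\sqrt Z,\,b/\sqrt Z\big).
\]
\end{lemma}

\begin{proof}
Let $F(u,\xi)=\int K(u,v)e(v\xi)\,dv$, and let $\varphi(g)=\sum_{z\in\Z^2}F(zg)$, a function on $\Gamma\backslash G$. Poisson summation in the second coordinate gives
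\[
\varphi(\sn(x)\sa(y))=\sqrt y\sum_{a,b\geq1}K(a\sqrt y,b\sqrt y)\,e(abx).
\]
By \eqref{K}, $\int K(t,s/t)\,dt/t=0$ for every $s$. Hence, for $\alpha\neq0$,
\[
\int_\R F(\alpha t,\beta t)\,dt=\int e(\beta s)\int K(\alpha t,s/t)\frac{dt}{|t|}\,ds=0.
\]
Also $F(0,\xi)=0$. So $F$ has integral zero on every line through the origin. This property passes to rotations and Lie derivatives of $F$. When Poisson summation is applied to these, the term $(a,b)=(0,0)$ vanishes, and the rest decays rapidly as $y\to\infty$. Thus $\mathcal D\varphi\ll\Delta^{O(1)}$.

Consider the function $\gamma\mapsto\varphi(\sa(1/Q)\gamma g)$ on $\Gamma^0(Q)\backslash\Gamma^0(M)=\PP^1(\Z/q)$, where each point has mass $1/q$. Let $\Psi(g)$ be its projection to $\bigotimes\mathrm{St}_p$. The vector $e_a$ equals $e(aj/q)$ at $\sn(Mj)$ and vanishes at the other points. Pairing with it selects the frequencies $n\equiv a$ modulo $q$, as required.
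\end{proof}

\section{The Horocycle Period}\label{period}

Let $\Psi_1,\Psi_2$ be forms of types $V_1,V_2$, with coefficients $c_1,c_2$. Write $q=q_0q_1$, where $q_1$ is the product of the primes with $V_{1,p}\not\simeq V_{2,p}$.

\begin{prop}\label{main}
Suppose $q_1\geq Q^\varepsilon$ and $Z\geq Q^{1+\varepsilon}$. Then for some $\delta\gg\varepsilon^2$,
\[
I:=\sum_{(n,q)=1}c_1(n;Z)\overline{c_2(n;Z)}\ll Q^{-\delta}\,\mathcal S(\Psi_1)\mathcal S(\Psi_2).
\]
\end{prop}

We may assume that $\mathcal S(\Psi_i)\leq1$ and that $Q$ is large. Let $r$ be the least even integer with $r\geq3+14/\varepsilon$, and set
\[
Y=Z/Q,\quad\eta=Q^{-\varepsilon/5},\quad T=Q^{\varepsilon/20},\quad R=\eta\sqrt Y,\quad D=Q^{\varepsilon/(120r)}.
\]
Then $\sqrt R\geq Q^{\varepsilon/7}\geq D$.

\subsection{Passage to Level One}
Define $\Phi_i(g)\in V_i\otimes\ell^2(\PP^1(\Z/M))$ by $\Phi_i(g)(\gamma)=\rho_i(\gamma)^{-1}\Psi_i(\gamma g)$, where each point has mass $1/M$. Then $\Phi_i$ is $\Gamma$-equivariant, and the action factors through $\mathrm{SL}_2(\Z/Q)$. Its derivatives of order at most $4$ are bounded by $1$.

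For $p\mid q_0$, identify $V_{1,p}$ with $V_{2,p}$ so that the Kirillov bases agree. The operator of \S\ref{defU} is then $1-E_p$, where $E_p$ projects onto the $\sn(\F_p)$-fixed vectors. For $p\mid M$, let $E_p$ be multiplication by the indicator function of $\{(\alpha:\beta):p\mid\alpha\}$. In both cases the conjugate $\gamma^{-1}E_p\gamma$ depends only on the line $\ell$ spanned by $v(\gamma)$ modulo $p$. Call it $E_{p,\ell}$.

The sum $\sum_\ell E_{p,\ell}$ equals $1$ if $p\mid M$. By Schur's lemma it equals $0$, $1+1/p$ or $2$ if $p\mid q_0$. For squarefree $d\mid q_0M$ and $\ell\in\PP^1(\Z/d)$, the projections $E_{d,\ell}=\prod_{p\mid d}E_{p,\ell}$ therefore satisfy
\begin{equation}\label{E}
\sum_\ell E_{d,\ell}\leq2^{\omega(d)}.
\end{equation}

From now on $U$ and $U_\gamma$ denote tensor products over $p\mid q_1$. Put
\[
\Theta(g)=\Big\langle\Big(U\otimes\prod_{p\mid q_0M}(1-E_p)\Big)\Phi_1(g),\,\Phi_2(g)\Big\rangle.
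\]
This function is left $\Gamma_\infty$-invariant, and it is bounded together with its first derivatives. The factors with $p\mid M$ retain exactly the cosets $\sn(j)$, $j$ modulo $M$. So \eqref{coef} and Parseval's formula give
\begin{equation}\label{horo}
I=\int_0^1\Theta(\sn(x)\sa(1/Y))\,dx.
\end{equation}

\subsection{Thickening and Folding}
Let $\mathcal B\subset\R^2$ be the disc of radius $R$ about $(0,\sqrt Y)$. Normalize Haar measure so that $\Gamma\backslash G$ has mass $1$. The set $\Omega=\{g\in\Gamma_\infty\backslash G:v(g)\in\mathcal B\}$ has measure $\Lambda\asymp R^2$. Its elements are $g=\sn(x)\sa(1/Y)b$, with $x\in\R/\Z$ and $b=1+O(\eta)$ lower triangular, and the measure is a product in these coordinates. For $0\leq t\leq T$ we have
\[
g\sn(t)=\sn(x+t/Y)\sa(1/Y)b',\qquad b'=\sn(-t)b\sn(t)=1+O(\eta T^2).
\]
Hence \eqref{horo} implies
\begin{equation}\label{thick}
I=\frac1{\Lambda T}\int_\Omega\int_0^T\Theta(g\sn(t))\,dt\,dg+O(Q^{-\varepsilon/10}).
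\end{equation}

Call $g$ \textit{good} if the lattice $\Z^2g$ has no nonzero vector shorter than $R^{-1/2}$. If $g\in\Omega$ is not good, then $cx$ is within $2(RY)^{-1/2}$ of an integer for some $1\leq c\leq2(Y/R)^{1/2}$. Such $x$ have measure $O(1/R)$. So we may restrict \eqref{thick} to good $g$.

We now fold onto $\Gamma\backslash G$ and expand $\prod(1-E_p)$. Let
\[
A_{d,\ell}(g)=\frac1\Lambda\sum_{\substack{\gamma\in\Gamma_\infty\backslash\Gamma,\ v(\gamma)g\in\mathcal B\\ v(\gamma)\in\ell\ \mathrm{mod}\ d}}U_\gamma,\qquad
B_{d,\ell}(g)=\frac1T\int_0^TF_{d,\ell}(g\sn(t))\,dt.
\]
Here $F_{d,\ell}(g)$ is the operator from $\bigotimes_{p\mid q_1}V_{2,p}$ to $\bigotimes_{p\mid q_1}V_{1,p}$ characterized by
\[
\tr\big(A\,F_{d,\ell}(g)\big)=\big\langle(A\otimes E_{d,\ell})\Phi_1(g),\Phi_2(g)\big\rangle\qquad\text{for all }A.
\]
We obtain
\begin{equation}\label{fold}
I=\sum_{d\mid q_0M}\mu(d)\int_{\substack{\Gamma\backslash G\\ g\ \mathrm{good}}}\ \sum_{\ell\in\PP^1(\Z/d)}\tr\big(A_{d,\ell}(g)B_{d,\ell}(g)\big)\,dg+O(Q^{-\varepsilon/10}).
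\end{equation}
By duality, $\|F_{d,\ell}\|_1\leq\|E_{d,\ell}\Phi_1\|\,\|E_{d,\ell}\Phi_2\|$. Together with \eqref{E} this gives
\begin{equation}\label{B1}
\|B_{d,\ell}(g)\|_1\leq1,\qquad\sum_\ell\|B_{d,\ell}(g)\|_1\leq2^{\omega(d)}.
\end{equation}

\subsection{The Operators $A_{d,\ell}$}

\begin{lemma}\label{lemA}
If $g$ is good, then $\|A_{d,\ell}(g)\|_\infty\ll1/\min(d,\sqrt R)$ and $\|A_{d,\ell}(g)\|_r\ll Q^{o(1)}$.
\end{lemma}

\begin{proof}
A sublattice of $\Z^2g$ of index $e$ has no nonzero vector shorter than $R^{-1/2}$. So the number of its points in $\mathcal B$ is
\begin{equation}\label{count}
\ll1+R^{3/2}+R^2/e\ll R^2/\min(e,\sqrt R).
\end{equation}
Taking $e=d$ proves the first bound.

Expand $\|A_{d,\ell}\|_r^r$ as $\Lambda^{-r}$ times a sum over tuples $(\gamma_1,\dots,\gamma_r)$. Each term is a product, over $p\mid q_1$, of traces as in Proposition \ref{trace}. Call the tuple \textit{degenerate at $p$} if fewer than four lines modulo $p$ occur exactly once. The local trace is at most $p+1$ in that case, and $O_r(1)$ otherwise. So
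\[
\|A_{d,\ell}(g)\|_r^r\ll Q^{o(1)}R^{-2r}\sum_{e\mid q_1}e\cdot\#\{\text{tuples degenerate at every }p\mid e\}.
\]

In a tuple degenerate at $p$, at least $(r-3)/2$ indices repeat the line of an earlier index. Fix the pattern of repetitions at each $p\mid e$; there are at most $r^{r\omega(e)}$ choices. Let $e_i$ be the product of the primes $p\mid e$ at which $i$ repeats an earlier line. Then $\prod_ie_i\geq e^{(r-3)/2}$. Once $\gamma_1,\dots,\gamma_{i-1}$ are chosen, $v(\gamma_i)$ lies in a sublattice of index $e_i$. By \eqref{count} it has $O(R^2e_i^{-\varepsilon/7})$ possible values. The number of tuples is thus
\[
\ll Q^{o(1)}R^{2r}e^{-\varepsilon(r-3)/14}\ll Q^{o(1)}R^{2r}/e.
\]
Summing over $e$ proves the second bound.
\end{proof}

\subsection{The Operators $B_{d,\ell}$}

\begin{lemma}\label{lemB}
The average of $\|B_{d,\ell}(g)\|_2^2$ over $\Gamma(Q)\backslash G$ is $O(Q^{-\varepsilon/60})$.
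\end{lemma}

\begin{proof}
The function $F=F_{d,\ell}$ is $\Gamma(Q)$-invariant. Its derivatives of order at most $4$ are bounded in the norm $\|\cdot\|_2$. Write $F=\overline F+F^0$, where $\overline F$ is its mean value.

For $\gamma\equiv1$ modulo $Q/q_1$ we have $F(\gamma g)=\rho_1(\gamma)F(g)\rho_2(\gamma)^{-1}$. So $\overline F$ intertwines the actions of $\mathrm{SL}_2(\Z/q_1)$. Every $\mathrm{SL}_2(\F_p)$-constituent of $V_{i,p}$ has dimension at least $(p-1)/2$. Hence each nonzero singular value of $\overline F$ has multiplicity at least $q_1^{1-o(1)}$. Since $\|\overline F\|_1\leq1$, we get $\|\overline F\|_2^2\ll q_1^{-1+o(1)}$.

Selberg's eigenvalue bound $3/16$ gives decay of matrix coefficients, uniformly over congruence quotients (cf.\ \cite[\S9.1]{Ven10}). In particular, a function $\phi$ of mean zero satisfies $\langle\phi(\cdot\,\sn(t)),\phi\rangle\ll(1+|t|)^{-1/3}\sum_{\mathcal D}\|\mathcal D\phi\|_{L^2}^2$. Apply this to the matrix entries of $F^0$ and sum. The mean square of $T^{-1}\int_0^TF^0(g\sn(t))\,dt$ is then $O(T^{-1/3})$. The lemma follows.
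\end{proof}

\subsection{Proof of Proposition \ref{main}}
By \eqref{B1} and the first bound of Lemma \ref{lemA}, the terms $d>D$ in \eqref{fold} contribute $O(Q^{o(1)}/D)$. For $d\leq D$ we use H\"older's inequality twice:
\[
|\tr(AB)|\leq\|A\|_r\|B\|_{r/(r-1)}\leq\|A\|_r\|B\|_1^{1-2/r}\|B\|_2^{2/r}.
\]
The function $\sum_\ell\|B_{d,\ell}(g)\|_2^{2/r}$ is $\Gamma$-invariant, so its integral may be computed on $\Gamma(Q)\backslash G$. By Lemmas \ref{lemA} and \ref{lemB} and Jensen's inequality, these terms contribute $O(DQ^{-\varepsilon/(60r)+o(1)})$. Altogether $I\ll Q^{-\varepsilon/(120r)+o(1)}$.\qed

\section{Applications to Sums of Hecke Eigenvalues}\label{appl}

\subsection{Preliminary Reductions}\label{red}
For Theorem \ref{A}, put $b=\lambda_{f_1}\lambda_{f_2}$, $\alpha=1$ and $V_i=V(f_i)$. For Theorem \ref{B}, put $b=\lambda_f$, $\alpha=1/2$, $V_1=V(f)$ and $V_2=\bigotimes\mathrm{St}_p$. Define $q_1$ as in \S\ref{period}.

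In both cases the relevant $L$-function is entire, of conductor at most $(Qq_1)^{2\alpha}$. For $L(s,f)$ this holds because $N=Qq_1$. For $L(s,f_1\times f_2)$, note that the local parameters have determinant $1$. If $p^k\|N$ with $k\geq2$, their breaks are at most $k/2-1$. So the tensor product has conductor exponent at most $2k$. If $p\mid q_0$, the two parameters are tame and have the same semisimple restriction to inertia. When this restriction is not scalar, the tensor product has no monodromy and at least two independent inertia invariants. When it is scalar, both representations are twists, by one character of order at most $2$, of representations of conductor exponent at most $1$. Either way the exponent at $p$ is at most $2$.

The convexity bound (cf.\ \cite{Li10}) now gives, for a $\Delta$-weight $w$,
\begin{equation}\label{convex}
\sum_nb(n)w(n/Z)\ll\Delta^{O(1)}Z^{1/2}(Qq_1)^{\alpha/2}(QZ)^{o(1)},
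\end{equation}
with or without the condition $(n,q)=1$. The Euler factors at $p\mid N$ cost only $Q^{o(1)}$, by \eqref{hecke}. Also by \eqref{hecke}, replacing a sharp dyadic cutoff by a $\Delta$-weight costs $O(Z\Delta^{-1/2}(QZ)^{o(1)})$ when $\Delta\leq Z$. So \eqref{convex} proves the theorems if $X>Q^3$ or $q_1\leq Q^{\varepsilon/2}$.

Assume then that $X\leq Q^3$ and $q_1>Q^{\varepsilon/2}$. Write $n=dn'$ with $d\mid q^\infty$ and $(n',q)=1$. We have $b(d)\ll d^{1/3}$ and $\sum_{d\mid q^\infty}d^{-1/3}\ll Q^{o(1)}$. So the terms with $d>Q^{\varepsilon/4}$ or $n'\leq XQ^{-\varepsilon/2}$ contribute $O(XQ^{-\varepsilon/12+o(1)})$. It remains to find $\delta>0$ such that
\begin{equation}\label{goal}
s(Z):=\frac1Z\sum_{(n,q)=1}b(n)w(n/Z)\ll Q^{-\delta},\qquad Q^{\alpha+\varepsilon/2}\leq Z\leq Q^3,
\end{equation}
whenever $w$ is a $\Delta$-weight supported in $[1,2]$ and $\Delta\leq Q^\delta$.

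\subsection{Proof of Theorem \ref{A}}
Apply Lemma \ref{newform} to $f_1$ with $W(y)=\sqrt y\,w(y)$. Apply it to $f_2$ with a fixed $W$ equal to $\sqrt y$ on $[1,2]$. Then $I=s(Z)$. Proposition \ref{main}, with $\varepsilon/2$ in place of $\varepsilon$, gives \eqref{goal}.\qed

\subsection{Proof of Theorem \ref{B}}
Write $\lambda^*(n)=\lambda_f(n)\mathbf 1_{(n,q)=1}$. Take $\Psi_1$ from Lemma \ref{newform}, with a fixed $W$ equal to $\sqrt y$ on $[1,4]$. Take $\Psi_2$ from Lemma \ref{theta}. Proposition \ref{main}, at length $Z^2$, gives some $\delta_1\gg\varepsilon^2$ such that
\begin{equation}\label{bil}
\frac1{Z^2}\sum_{a,c\geq1}\lambda^*(ac)K(a/Z,c/Z)\ll\Delta^{O(1)}Q^{-\delta_1},\qquad Z\geq Q^{1/2+\varepsilon/8}.
\end{equation}
By \eqref{K} and the Hecke relations,
\[
s(Z)^2-s(Z/2)s(2Z)=\sum_{(d,N)=1}\frac1{Z^2}\sum_{a,c\geq1}\lambda^*(ac)K(ad/Z,cd/Z).
\]
Let $Q^{1/2+\varepsilon/4}\leq Z\leq2Q^3$. For $d\leq Q^{\varepsilon/8}$ use \eqref{bil} with $Z/d$ in place of $Z$. Each of the other terms is $O(d^{-2}Q^{o(1)})$ by \eqref{hecke}. So, if $\Delta$ is a small enough power of $Q$, there is $\beta\gg\varepsilon^2$, which we take less than $1/2$, such that
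\begin{equation}\label{wron}
s(Z)^2-s(Z/2)s(2Z)\ll Q^{-2\beta}
\end{equation}
throughout this range.

We conclude with a maximum principle. Let $Z$ be as in \eqref{goal}. Include it in a sequence $Z_j=2^jZ_0$, $0\leq j\leq J$, with
\[
Q^{1/2+\varepsilon/4}\leq Z_0<2Q^{1/2+\varepsilon/4},\qquad Q^3\leq Z_J<2Q^3.
\]
Put $s_j=s(Z_j)$ and $h_j=2^{\beta j/3}\exp(j^2/J^2)$, so that $h_j\ll Q^\beta$. We have $h_0|s_0|\ll Q^{o(1)}$ by \eqref{hecke}, and $h_J|s_J|\ll1$ by \eqref{convex}. Suppose that $h_j|s_j|$ is largest at an index $0<j<J$. Then
\[
|s_{j-1}s_{j+1}|\leq\frac{h_j^2}{h_{j-1}h_{j+1}}|s_j|^2=e^{-2/J^2}|s_j|^2.
\]
So \eqref{wron} gives $s_j\ll JQ^{-\beta}$, and $h_j|s_j|\ll\log Q$. In every case the maximum is $O(Q^{o(1)})$. Therefore
\[
s(Z)\ll Q^{o(1)}(Z/Z_0)^{-\beta/3}\ll Q^{-\beta\varepsilon/12+o(1)},
\]
which is \eqref{goal}.\qed

\subsection{Proof of Corollaries \ref{dist} and \ref{sign}}
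At $p\mid N$, the reciprocal of the Euler factor of $\sum b(n)n^{-s}$ is a polynomial in $p^{-s}$ of degree at most $2$, with bounded coefficients. So
\[
\sum_{n\leq X,\ (n,N)=1}b(n)=\sum_{d\mid N^2}c(d)\sum_{n\leq X/d}b(n),\qquad c(d)\ll N^{o(1)}.
\]
Apply the theorems when $d\leq X^{\varepsilon/4}$, and \eqref{hecke} otherwise. We see that both theorems remain true under the restriction $(n,N)=1$.

Let $X\geq Q^{1+\varepsilon}$, and suppose that $\lambda_{f_1}(\ell)=\lambda_{f_2}(\ell)$ for all primes $\ell\leq X$ not dividing $N$. The restricted sum is then $\sum_{n\leq X,\,(n,N)=1}\lambda_{f_1}(n)^2$. By \S\ref{red}, $L(s,f_1\times f_1)$ has conductor at most $Q^2$. Its residue at $s=1$ is $\gg N^{-o(1)}$, by \cite{HL94} and, for dihedral forms, Siegel's theorem. The contour shift behind \eqref{convex} shows that the sum is $\gg X^{1-o(1)}$. For large $X$ this contradicts Theorem \ref{A}, and Corollary \ref{dist} follows.

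For Corollary \ref{sign} we argue as in \cite{IKS07}. Let $X\geq Q^{1/2+\varepsilon}$, and suppose that $\lambda_f(n)\geq0$ for all $n\leq X$ coprime to $N$. The relation $\lambda_f(\ell)^2=1+\lambda_f(\ell^2)$ gives $\lambda_f(\ell)\geq1$ for primes $\ell\leq\sqrt X$ not dividing $N$. Products of three distinct such primes in $(X^{1/3}/2,X^{1/3}]$ contribute $\gg X/(\log X)^3$ to the restricted sum. For large $X$ this contradicts Theorem \ref{B}.\qed

\end{document}
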